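# Generic relations in the Cremona group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathbf k$ be an algebraically closed field. We show that generic plane Cremona transformations of large degree generate a free group, and that every quotient of this free group without relations of length one or two embeds in a quotient of the Cremona group. In particular, if $g$ is generic of degree at least $25$, then $g^n$ generates a proper normal subgroup for every $n\ge 3$, and the exponent $3$ is optimal. Every group of cardinality at most $|\mathbf k|$ embeds in a simple quotient of the Cremona group.

## 1. Introduction

### 1.1. The Cremona group

Let $G=\mathrm{Bir}(\mathbb P^2_{\mathbf k})$, where $\mathbf k$ is algebraically closed of any characteristic, and write $\langle\!\langle R\rangle\!\rangle$ for the normal closure in $G$ of a subset $R$. Cantat and Lamy [CL] proved that $G$ is not simple, by finding elements whose high powers have a proper normal closure. We determine how short such relations can be for generic elements.

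Let $\mathsf{Bir}_d$ be the variety of transformations of degree $d$. Its component of largest dimension, $\mathsf V_d$, is formed by the Jonquières maps of degree $d$, composed on both sides with linear maps. As in [CL], a property is **generic** if it holds on a dense Zariski open set, and **general** if it holds outside countably many proper closed sets.

**Main Theorem.** *There is an absolute constant $d_0$ with the following property. Let $W$ be an irreducible component of $\mathsf{Bir}_d$. Assume that $d\ge d_0$, or that $W=\mathsf V_d$ and $d\ge25$. For every $r\geq 1$ there is a dense open set $U_r\subset W^r$ such that each $(g_1,\dots,g_r)\in U_r$ is a basis of a free subgroup $F\subset G$, and*
$$\langle\!\langle R\rangle\!\rangle\cap F=R$$
*for every normal subgroup $R$ of $F$ containing no reduced word of length $1$ or $2$.*

**Remark 1.1. a.–** Lonjou [Lo] extended non-simplicity to arbitrary fields. Shepherd-Barron [SB] and Cantat, Guirardel and Lonjou [CGL] studied which elements have a power with proper normal closure; the powers there are sufficiently large or sufficiently divisible. For higher dimensions, see [BLZ, BSY, LS].

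**b.–** Extension properties for normal subgroups go back to Delzant [De] and Olshanskii [Ol], and apply to $G$ through [DGO]. The new point is the threshold on the length of the relations.

### 1.2. Powers of generic elements

Theorem A of [CL] concerns general elements of $\mathsf V_d$ over $\mathbf C$. In the long version of that paper, $g^n$ is shown to have a proper normal closure for $n\ge 201021$, and for $n\ge375$ when $d\ge e^{10796}$. The other components are not treated, and it is asked whether $n=1$ suffices for large $d$.

**Theorem A.**

1. *Let $W$ be as in the Main Theorem. For generic $g\in W$ and all $n\ge3$, the image of $g$ in $G/\langle\!\langle g^n\rangle\!\rangle$ has order exactly $n$.*
2. *Let $d\ge2$. Every $g\in\mathsf V_d$ satisfies $\langle\!\langle g\rangle\!\rangle=G$. The elements such that $\langle\!\langle g^2\rangle\!\rangle=G$ are Zariski dense in $\mathsf V_d$.*
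3. *If $m$ is large, a product $g$ of $m$ generic quadratic maps satisfies $\langle\!\langle g\rangle\!\rangle\ne G$.*

Assertion (1) is the case $r=1$ of the Main Theorem. By (2), neither length $1$ nor length $2$ can be allowed there. The first half of (2), an easy consequence of a lemma of Gizatullin, answers the question of [CL] negatively. Over $\mathbf C$, the maps in (3) are dense in a component of $\mathsf{Bir}_{2^m}$ [BCM], so the answer is positive for some other components.

**Remark 1.2.** For $d\geq 25$, the optimal exponent for *generic* elements of $\mathsf V_d$ is thus $3$. For *general* elements it is $2$ or $3$, and we do not know which. We do not claim that $25$ is optimal, and we have not computed $d_0$.

### 1.3. Simple quotients

By [DGO], every countable group embeds in a quotient of $G$. Since $|G|=|\mathbf k|$, both cardinalities in the next statement are the largest possible.

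**Theorem B.** *Every group of cardinality at most $|\mathbf k|$ embeds in a simple quotient of $G$. The group $G$ has $2^{|\mathbf k|}$ maximal normal subgroups.*

### 1.4. Description of the paper

We use the infinite dimensional hyperbolic space of [CL], but replace coarse small cancellation by an area computation, modelled on the $6$-theorem of Agol and Lackenby [Ag, La]. Part A turns a relation into a hyperbolic surface whose ideal vertices are pencils of rational curves. At one vertex this yields a short identity in the Jonquières group.

Part B excludes such identities, for $\mathsf V_d$ in §4 and for the other components in §5. Section 6 proves Theorem A(2), and §7 proves Theorem B.

# Part A. Hyperbolic geometry and diagrams

## 2. Pencils and horoballs

### 2.1. The Picard–Manin space

We refer to [CL, §4] for this construction. The Picard–Manin lattice has an orthogonal basis formed by the class $H$ of a line and the classes $E_p$ of all points, proper or infinitely near. The group $G$ preserves the intersection form, the nef classes and the canonical form $u\mapsto K\cdot u$. It acts on a hyperbolic space $\mathbb H$, where $\cosh \operatorname{dist}(u,u')=u\cdot u'$.

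A **plane** is a class in the orbit of $H$. A **pencil** is a class in the orbit of $H-E_p$. The product of a pencil with a plane, or with another pencil, is a positive integer.

A pencil $P$ determines upper half-space coordinates on $\mathbb H$, with $P$ at infinity. The **height** and **position** of $u$ are
$$z(u)=\frac1{\sqrt2\,u\cdot P},\qquad \pi(u)=\frac{u}{u\cdot P}\bmod P .$$
Differences of positions lie in $P^\perp/P$, which has the Euclidean norm $\|w\|^2=-w^2/2$. Planes have height less than $1$. For pencils $Q,Q'\ne P$,
$$\|\pi(Q)-\pi(Q')\|^2=\frac{Q\cdot Q'}{(P\cdot Q)(P\cdot Q')}. \tag{2.1}$$
The horoballs $\{z\geq 1\}$ of $P$ and $Q$ are at distance $\log(P\cdot Q)\geq 0$.

### 2.2. The Jonquières group

Let $P_0,Q_0$ be the pencils $x=\text{const}$ and $y=\text{const}$ in affine coordinates, and let $\mathbb F_0=\mathbb P^1\times \mathbb P^1$. The stabilizer $J$ of $P_0$ consists of the maps
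$$c(x,y)=(b(x),M(x)\cdot y),$$
where $b\in \mathsf{PGL}_2(\mathbf k)$ and $M$ is a matrix of coprime binary forms of the same degree. This degree is $\delta(c)=Q_0\cdot cQ_0$. The **singular fibres** of $c$, along which it is not an automorphism of $\mathbb F_0$, correspond to the zeros of $\det M$. There are at most $2\delta(c)$ of them.

The space $P_0^\perp/P_0$ is an orthogonal sum indexed by the fibres of $\mathbb F_0$: each summand is spanned by the $E_p$ with $p$ above that fibre. The vector $\pi(Q_0)-\pi(cQ_0)$ has squared norm $\delta(c)$. Each singular fibre contributes at least $1/2$ to it, because it carries a base point of $cQ_0$.

### 2.3. A forest

Let $g_1,\dots,g_r$ have degree $d\ge4$, and suppose that no two of the $2r$ maps $g_i^{\pm1}$ have a common base point. This is a generic condition. Let $X_i$ be the blow-up of the base points of $g_i^{-1}$ and $\Lambda_i$ its Néron–Severi group. The segment $S_i=[H,g_iH]$ lies in $\Lambda_i\otimes\mathbf R$ and has length $L=\operatorname{arccosh}d$.

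Classes taken from two different lattices among the $\Lambda_i$ and $g_i^{-1}\Lambda_i$ satisfy
$$u\cdot u'=(u\cdot H)(u'\cdot H). \tag{2.2}$$
So the segments $[H,g_i^{\pm1}H]$ are pairwise orthogonal. Since $\sinh^2(L/2)>1$, their perpendicular bisectors are disjoint. By ping-pong, the $g_i$ are a basis of a free group $F$.

Let $\mathcal T$ be the graph with vertex set $G$ in which the edge $(f,i)$ joins $f$ to $fg_i$. It is a forest, whose trees are the cosets $fF$. Choose a pencil $P_i\in\Lambda_i$ for each $i$. To an edge $e=(f,i)$ attach the translates $X_e$, $S_e$, $P_e$ of $X_i$, $S_i$, $P_i$ by $f$.

If two edges $e,e'$ meet at $f$ and $H_*=fH$, then (2.2) gives $P_e\ne P_{e'}$ and
$$\operatorname{dist}\big(H_*,(P_e,P_{e'})\big)=\operatorname{arccosh}\sqrt2 . \tag{2.3}$$

## 3. Diagrams

Let $R$ be a normal subgroup of $F$. We say that $R$ **extends** if $\langle\!\langle R\rangle\!\rangle\cap F=R$ and $\langle\!\langle R\rangle\!\rangle\cap J=\{1\}$. In this section we assume that $R$ does not extend.

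### 3.1. Minimal diagrams

A **relation** is a flat $G$-bundle on a punctured sphere with the following monodromies. One puncture is *exceptional*, with monodromy conjugate to an element of $F\setminus R$ or of $J\setminus\{1\}$. The others have monodromy conjugate to non-trivial elements of $R$. Our assumption says that a relation exists. Pencils and edges of $\mathcal T$ are understood in the associated bundles, and are compared by parallel transport.

A **diagram** for a relation is a collection of polygons, called **cells**, and of points, called **vertices**, subject to the following rules.

- Each puncture is the centre of a cell, except that an exceptional puncture of the second kind is a vertex.
- The other vertices, called *ordinary*, are the points at which corners of cells lie. Cells are embedded and disjoint, except that corners may coincide.
- If the monodromy at the centre of a cell is conjugate to the cyclically reduced word $w$, the cell has $|w|$ corners. They are **labelled** by the successive edges of the corresponding line in $\mathcal T$.
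- Each vertex carries a pencil, invariant under the local monodromy, which equals $P_e$ for the label $e$ of each corner at this vertex.

Every relation has a diagram: draw small disjoint polygons. Among all diagrams of all relations, fix one that minimizes the number of punctures, then the number of cells, then the number of vertices.

**Lemma 3.1.**

1. *Pull the cells slightly off the vertices, and let $\alpha$ be a simple arc outside the cells, with its ends on their boundaries. Suppose that transport along $\alpha$ carries an edge of the first line to an edge of the second. Then both ends are on the same cell, and $\alpha$ bounds, together with a boundary path of this cell, a disc without punctures.*
2. *Let $\alpha$ be a simple arc between vertices, otherwise disjoint from the diagram, along which their pencils agree. Then $\alpha$ is a loop bounding a disc that contains no cell and no other vertex.*

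*Proof.* (1) The two lines lie in the same tree, which we identify with $F$. If the cells are different, merge them along $\alpha$. The new monodromy is a product of $F$-conjugates of the old ones, and lies in $R$ exactly when neither cell is exceptional. Erasing it if it is trivial, we get a relation with fewer punctures.

If the cells coincide, the complement of the cell and $\alpha$ consists of two discs, whose boundary monodromies lie in $F$. Suppose that both contain punctures. Choose one, $\Delta$, that does not contain the exceptional puncture, and let $w$ be its monodromy. If $w\notin R$, replace the complement of $\Delta$ by one exceptional puncture. If $w\in R$, merge $\Delta$ with the cell. In both cases the number of punctures drops.

(2) If the ends of $\alpha$ are different, contracting it removes a vertex. So $\alpha$ is a loop at a vertex $v$. Suppose that each side of it contains a cell or a vertex, and choose a side $\Delta$ whose interior does not contain the exceptional puncture. It contains a cell, and its monodromy fixes the pencil of $v$. If this monodromy is trivial, erase the punctures of $\Delta$. Otherwise crush the other side to $v$, which becomes the exceptional vertex. Both operations contradict minimality. ∎

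Apply (1) to a short arc through an ordinary vertex. Since the edges of a line are distinct, we obtain that *different corners at an ordinary vertex have different labels*.

### 3.2. The hyperbolic surface

Let $\Sigma$ be the complement of the vertices and of the open cells. It is bounded by the sides of the cells. The two ends of a side carry different pencils, so no component of $\Sigma$ is a monogon. We regard the bigons as degenerate surfaces of area $0$, and choose ideal triangulations of the other components.

By Lemma 3.1(2), each triangle has three distinct pencils at its vertices. Give it the metric of the corresponding ideal triangle of $\mathbb H$. Then $\Sigma$ becomes a complete hyperbolic surface with geodesic boundary; an exceptional vertex without corners is a cusp, because its monodromy preserves heights. On the universal cover of each component we get an equivariant $1$-Lipschitz map $\Phi$ to $\mathbb H$, isometric on triangles and on sides.

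If the diagram has $V$ vertices, $N$ cells and $C$ corners, Euler's formula gives
$$\operatorname{Area}(\Sigma)=\pi\,(2V+2N-C-4). \tag{3.1}$$

Near an ideal vertex of the universal cover, the height relative to its pencil pulls back to a height function of the hyperbolic plane. Call $\{z>1\}$ the **standard horoball** of this ideal vertex.

**Lemma 3.2.** *The standard horoballs are pairwise disjoint.*

*Proof.* Shrink them all by the same amount until they are disjoint, then expand them until a first tangency occurs. The geodesic through the point of tangency is made of two vertical rays in horoballs with disjoint interiors. It therefore projects to a side or to an essential simple arc. By Lemma 3.1(2), its ends carry distinct pencils $P,Q$. As $\Phi$ is $1$-Lipschitz, the signed distance between their standard horoballs is at least $\log(P\cdot Q)\ge0$. This distance is the smallest one among all pairs. ∎

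### 3.3. A vertex of small area

An ordinary vertex $v$ with $q$ corners is adjacent to $q$ **spikes** of $\Sigma$, each bounded by two sides. Let $P_l^-,P_l^+$ be the pencils at the far ends of the sides of the $l$-th spike. Let $a(v)$ be the total area in $\Sigma$ of the standard horoballs of these spikes.

Develop a spike in the upper half-plane, with $v$ at infinity. Its sides become vertical lines. Cutting it into triangles shows that the Euclidean width between them is at least $\|\pi(P_l^+)-\pi(P_l^-)\|$.

**Proposition 3.3.** *Suppose that $R$ contains no reduced word of length $1$ or $2$.*

1. *Some ordinary vertex satisfies $a(v)<(6-q)\pi/3$.*
2. *If $P_e\cdot P_{e'}=1$ for all adjacent edges $e,e'$, some ordinary vertex satisfies*
$$\sum_{l=1}^q\|\pi(P_l^+)-\pi(P_l^-)\|<6-q .$$

*Proof.* Every cell other than the exceptional one has at least three corners. Whichever kind the exceptional puncture is, (3.1) gives
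$$\operatorname{Area}(\Sigma)<\frac\pi3\sum_{v\text{ ordinary}}(6-q(v)).$$
Together with Lemma 3.2, this proves (1).

In case (2), every side is covered by the closed horoballs of its two ends, so it meets no other standard horoball. The horoball of a spike is therefore a full sector, whose area equals its width. Double $\Sigma$ along its boundary. By Böröczky's theorem, disjoint embedded cusp neighbourhoods fill at most $3/\pi$ of the area of a complete hyperbolic surface of finite area ([Bö]; see [Pu, Theorem 8.45]). Hence $\sum a(v)<\sum(6-q(v))$. ∎

# Part B. Algebraic geometry and the Cremona group

## 4. Chains of Jonquières maps

### 4.1. A cancellation lemma

Let $Y=\mathbb P(\mathcal E)$, where $\mathcal E=\mathcal O\oplus\mathcal O$ or $\mathcal O\oplus\mathcal O(1)$ on $\mathbb P^1$. View $J$ as the group of birational maps of $Y$ that preserve the ruling. In this section singular fibres are taken with respect to $Y$.

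Fix a finite set of birational maps $\lambda\colon\mathbb F_0\dashrightarrow Y$ over $\mathbb P^1$. An element of $J$ has **size** $\delta$ if it can be written $\lambda c'\lambda'^{-1}$, with $\lambda,\lambda'$ in this set and $\delta(c')\le\delta$. For a given action on the base, such elements depend on at most $4\delta+3$ parameters.

Let $M_1,\dots,M_r$ be generic sections of $\operatorname{End}(\mathcal E)\otimes\mathcal O(n)$, with $n\ge 10$. They define maps $j_i\in J$ that act trivially on the base. Each $j_i$ has $2n$ singular fibres. Over a zero $x$ of $\det M_i$, the map $j_i$ is the elementary transformation at $\ker M_i(x)$, and $j_i^{-1}$ is the one at $\operatorname{im}M_i(x)$.

A **chain** is an identity
$$j^{(1)}c_1\,j^{(2)}c_2\cdots j^{(q)}c_q=1,\qquad j^{(l)}\in\{j_i^{\pm1}\},\quad c_l\in J,$$
such that $c_l\ne1$ whenever $j^{(l+1)}=(j^{(l)})^{-1}$, with indices modulo $q$. The $j^{(l)}$ are its **jumps** and the $c_l$ its **gaps**. The partial products identify the base lines of all the factors, so their singular fibres can be compared.

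**Lemma 4.1.** *Fix $\delta$. For generic $M_i$, consider a chain with $q\le5$. Suppose that each jump has at most $\gamma$ singular fibres that are singular for some gap. If $q$ is even, suppose also that all gaps but at most one have size $\delta$, and that $n\ge4\delta+4$ for $q=2$ and $n\ge16\delta+20$ for $q=4$. Then*
$$2n\le\gamma+4(q-1)+\nu,\qquad 
\nu=\begin{cases}0&q\text{ odd},\\ 4\delta+3&q=2,\\ 8\delta+9&q=4.\end{cases}$$

*Proof.* We establish three bounds. They are constructible conditions on the $M_i$, so we may check them at the geometric generic point. The values of the $M_i$ at any $n$ distinct points can be prescribed arbitrarily. We use this as follows: if these values satisfy $m$ independent conditions, and the points and conditions are defined over a field of transcendence degree $\tau$, then $m\le\tau$.

*Shared fibres.* By this principle, any ten zeros of the $\det M_i$ are algebraically independent. In particular, distinct sets of four zeros are not projectively equivalent. So if a homography sends five zeros of $\det M_i$ to zeros of $\det M_{i'}$, then $i=i'$ and the homography is the identity.

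Call two jumps **aligned** if they come from the same $j_i$ and the identification between their bases is the identity. Jumps that are not aligned share at most four singular fibres. Call a singular fibre of a jump **clean** if it is singular neither for a gap nor for a jump not aligned with it. Every jump has at least $2n-\gamma-4(q-1)$ clean fibres. It suffices to find a jump with at most $\nu$ of them.

At a clean fibre, the chain defines a closed path in the Bruhat–Tits tree of that fibre, with one step for each jump of the alignment class. (See [LPU] for this use of trees.) A class of odd cardinality therefore has no clean fibre. We may assume that all classes are even, so that $q=2$ or $4$.

*Backtracking across a gap.* Let $c$ be a gap of size $\delta$ between two aligned jumps, given by the matrix $M$. It acts trivially on the base. Suppose that the path backtracks across $c$ at the clean fibres $x_1,\dots,x_h$, with $h\le n$. Then $c(x_a)$ sends one of the lines $\ker M(x_a)$, $\operatorname{im}M(x_a)$ to one of them. With $\det M(x_a)=0$, this makes two conditions on $M(x_a)$.

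The only exception occurs when the jumps are inverse to each other and $c(x_a)$ is the identity. Then $c\neq1$, so $x_a$ is algebraic over the parameters of $c$. If there are $h'$ exceptions, we get $2h-h'\le(4\delta+3)+h-h'$. Thus $h\le4\delta+3$. As $n\geq 4\delta+4$, this bounds the total number of such fibres.

*Backtracking across another jump.* Let two aligned jumps be separated by $c\,j'c'$, where $c,c'$ have size $\delta$ and $j'$ is not aligned with them. The base maps of $c$ and $c'$ are mutually inverse, so $(c,c')$ depends on at most $8\delta+9$ parameters.

Backtracking at a clean fibre $x_a$ is a non-trivial linear condition on the value of the matrix of $j'$ at a point $b(x_a)$; for an inverse, use the adjugate. This value is invertible, so it is not one of the values $M(x_{a'})$. If $2h\le n$, we obtain $2h$ independent conditions, and $2h\le(8\delta+9)+h$. Hence there are at most $8\delta+9$ such fibres.

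*Conclusion.* For $q=2$, the path backtracks across both gaps at each clean fibre, and one gap has size $\delta$. For $q=4$ there are three cyclic patterns of classes.

- For $AABB$, the gap inside one of the two pairs has size $\delta$.
- For $ABAB$, one of the two ways of going from $A$ to $A$ uses only gaps of size $\delta$.
- For $AAAA$, choose two consecutive gaps of size $\delta$. A closed path of length four in a tree backtracks at one of any two consecutive vertices, so there are at most $2(4\delta+3)$ clean fibres.

In each case some jump has at most $\nu$ clean fibres. ∎

### 4.2. The chain at a vertex

Suppose given elements $a_i\in G$ with $a_iP_0=P_i$, and maps $j_i$ as above. To a corner labelled $(f,i)$ attach two **frames**: $fa_i$ on the side corresponding to the end $f$ of the label, and $fa_ij_i$ on the other side.

Turn around an ordinary vertex and take the ratios of consecutive frames. Corners give jumps and spikes give gaps, and the product is $1$. A trivial gap between inverse jumps would mean that two corners have the same label. So we obtain a chain.

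### 4.3. Proof of the Main Theorem for $\mathsf V_d$

Let $Y$ be the blow-up of $\mathbb P^2$ at the base point $p$ of $P_0$, and let $n=d-1\ge24$. A generic $r$-tuple of $\mathsf V_d$ can be written
$$g_i=a_i\,j_i\,a_i'^{-1},$$
where we first choose generic $a_i,a_i'\in\mathsf{PGL}_3(\mathbf k)$, and then generic $j_i$ as in §4.1. Put $P_i=a_iP_0$. Each $P_e$ is a pencil of lines in both planes at the ends of $e$, so adjacent edges satisfy $P_e\cdot P_{e'}=1$.

Suppose that $R$ has no word of length $1$ or $2$ and does not extend. Take the vertex given by Proposition 3.3(2), and its chain. Put $\delta_l=P_l^-\cdot P_l^+$. By (2.1),
$$\sqrt{\delta_1}+\dots+\sqrt{\delta_q}<6-q. \tag{4.1}$$

In the frame of its side, $P_l^\pm$ is the pencil of lines through a point $o\ne p$. This point belongs to a finite set depending only on the $a_i$ and $a_i'$. For the maps $\lambda$ we take the inverses of the elementary transformations $Y\dashrightarrow\mathbb F_0$ at these points. Then $c_l$ has size $\delta_l$, and at most $2\delta_l+2$ singular fibres.

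If $q=1$, then $\delta_1=(H-E_o)\cdot j_i(H-E_{o'})=d\ge25$, since $j_i$ is generic. This contradicts (4.1).

If $q=2$, let $\delta_1\le\delta_2$. Then $\delta_1\le3$, and Lemma 4.1 gives
$$2n\le 6\delta_1+2\delta_2+11\le2(\sqrt{\delta_1}+\sqrt{\delta_2})^2+11<43 .$$

If $q=3$, then $\sum\delta_l\le8$, so $2n\le22+8$.

If $q=4$, three of the $\delta_l$ vanish and the fourth is at most $3$, so $2n\le14+12+9$.

If $q=5$, all the $\delta_l$ vanish, so $2n\le10+16$.

Each of these bounds contradicts $2n\ge48$. ∎

## 5. The remaining components

### 5.1. Generic blow-ups

Maps of a given homaloidal type form an irreducible family. Indeed, iterated blow-ups of the plane have an irreducible parameter space, and a birational morphism to $\mathbb P^2$ deforms with the surface. Every component of $\mathsf{Bir}_d$ is the closure of such a family; see [BCM, BC] for more precise results.

Let $W$ be any of these families, with $d$ large enough that the number $s$ of base points is at least $9$. At the geometric generic point of $W^r$, the $X_i$ are blow-ups of algebraically independent points.

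A basis $(H,E_1,\dots,E_s)$ of $\Lambda_i$ is **geometric** if it comes from a birational morphism to $\mathbb P^2$. We use the following results of Nagata [Na]; see also [Har]. The geometric bases form one orbit of the Weyl group. The points of each geometric basis are again independent, up to a projective transformation. The surface contains no smooth rational curve of self-intersection $\le-2$.

We argue at the geometric generic point. Only finitely many classes of $\Lambda_i$ will be involved:

- the pencils whose horoballs meet $S_i$, or the rays from its ends to $P_i$;
- the contractions of their conic bundles;
- the geometric bases whose plane has, with some $u\in S_i$, at most twice the minimal possible product.

The conditions that we use on these classes are constructible. The conclusions therefore hold on a dense open subset of $W^r$.

A pencil that gives height greater than $1$ to a point $u$ of $\Lambda_i\otimes \mathbf R$ belongs to $\Lambda_i$. Otherwise its orthogonal projection to $\Lambda_i$ has square at least $1$, and so $u\cdot P\ge1$.

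For a pencil $P\in\Lambda_i$, choose a geometric basis with $P=H-E_1$. The singular fibres of its conic bundle are $E_a+(P-E_a)$, for $a\ge2$. Put $\mu=u\cdot P$ and $t_a=u\cdot E_a/\mu$, so that $t_a\in[0,1]$ if $u$ is nef. Direct computation gives
$$\|\pi(u)-\pi(u')\|^2=\frac12\sum(t_a-t_a')^2,\qquad \sum t_a(1-t_a)=2+\frac{u^2}{\mu^2}+\frac{K\cdot u}{\mu}. \tag{5.1}$$

**Lemma 5.1.**

1. *If the first nine points of geometric bases of $X_i$ and $X_{i'}$ are projectively equivalent, in order, then $i=i'$ and the bases have the same $H,E_1,\dots,E_9$.*
2. *Let $P\in \Lambda_i$ and $P'\in\Lambda_{i'}$ be pencils with $(i,P)\ne(i',P')$. No isomorphism between their base lines sends eight singular fibres to singular fibres.*

*Proof.* The case $i\ne i'$ follows from independence. For $i=i'$ we use the classical specialization to a cubic (compare [Na, Har]). Move the $s$ points to independent points of a nodal cubic $\Gamma$. The restriction map
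$$\chi\colon K^\perp\to\operatorname{Pic}^0(\Gamma)=\mathbb G_m$$
is then injective. Hence all Weyl translates of the standard basis stay geometric, with distinct points, no three of them collinear. Projective equivalences and equalities of cross-ratios persist.

(1) The nine points lie on a unique cubic. So the equivalence induces an automorphism of $\Gamma$, which acts on $\mathbb G_m$ by $\pm1$. Since $\chi$ is injective, $\alpha'=\pm\alpha$ for all $\alpha\in K^\perp$ in the span of $H,E_1,\dots,E_9$. Here the sign does not depend on $\alpha$, and a prime denotes the corresponding class for the second basis.

For $\Theta=3H-E_1-\dots-E_9$, both $\Theta$ and $\Theta'$ are effective, so the sign is $+$. Thus $H'\cdot\Theta=3$, which forces $H'$ to have multiplicity $0$ outside the nine points. Now $H'-H$ is orthogonal to all the $\alpha$, so it is a multiple of $\Theta$. From $H'^2=1$ we get $H'=H$. Taking $\alpha=H-3E_a$ gives $E'_a=E_a$.

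(2) In the multiplicative coordinate $\xi$ of $\Gamma$, the pencil $P$ restricts to a map $\xi\mapsto\xi+\tau/\xi$. Up to a unit, the difference of its values at the singular fibres $a$ and $b$ is
$$\big(1-\chi(E_a-E_b)\big)\big(1-\chi(P-E_a-E_b)\big).$$
These are Laurent polynomials in the parameters of the points, and non-proportional classes give coprime binomials.

If the cross-ratios of eight singular fibres agree with those for $P'$, each of the classes $E_a-E_b$ and $P-E_a-E_b$ is therefore proportional to a class of the same kind for $P'$. So they are orthogonal to $P'$, and so is $2E_a-P$. This means that $t_a(P')=1/2$ for eight values of $a$. But (5.1) gives $\sum t_a(1-t_a)=2-2/\mu<2$. ∎

Let $D$ be a large absolute constant, to be chosen in §5.2. Call $W$ **deep** if some point of $S_i$ has height greater than $D$ relative to some pencil, and **thick** otherwise. This depends only on the homaloidal type.

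### 5.2. Deep families

**Proposition 5.2.** *If $W$ is deep and the $g_i$ are generic, every $R$ without words of length $1$ or $2$ extends.*

*Proof.* Take for $P_i$ a pencil as in the definition, with the same numerical class for all $i$. Below, $O(1)$ denotes a bound independent of $D$, $W$ and $r$.

*The jumps.* By (5.1), the position of a plane of $\Lambda_i$ is within $1$ of a vertex of the cube $[0,1]^{s-1}$. These vertices correspond to the contractions of the conic bundle onto $\mathbb F_0$ or $\mathbb F_1$, and the two kinds alternate. We thus find pencils $Q,Q'\in\Lambda_i$, with $Q\cdot P_i=Q'\cdot P_i=1$, whose positions are within $2$ of those of $H$ and $g_iH$.

The ends of $S_i$ have height less than $1$. So $n=Q\cdot Q'$ satisfies $\sqrt n\ge2D-6$. Write $Q=a_iQ_0$ and $Q'=a_ij_iQ_0$, where $a_iP_0=P_i$ and $j_i$ is given by a matrix of degree $n$ on $Y=\mathbb F_0$. The $2n$ base points of $Q'$ on $\mathbb F_0$ are independent, so these matrices may be taken generic.

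By (2.2), the position of the pencil of an adjacent edge is within $1$ of that of the common plane. It is therefore within $3$ of $\pi(Q)$ or $\pi(Q')$, as appropriate.

*The gaps.* Suppose that $R$ does not extend. Take the vertex $v$ of Proposition 3.3(1), with pencil $P$, and its chain. We have $q\le5$ and $a(v)<5\pi/3$.

When a spike at $v$ is developed, the surface appears as the part of a vertical strip above a family of disjoint semicircles, which are lifts of sides. Above a semicircle of radius at least $4$, the standard horoball has area at least $2\arccos(1/4)>5\pi/6$. So there is at most one such *large* semicircle among all the spikes at $v$. Over every other abscissa, the surface contains all points of height greater than $4$. These abscissas thus have total length at most $4a(v)<21$. In particular, a spike without a large semicircle gives a gap with $\delta(c_l)=O(1)$.

Consider a spike with a large semicircle. Its image under $\Phi$ is a geodesic $(A,A')$, where $A=P_e$ and $A'=P_{e'}$ for two adjacent edges with common plane $H_*$. The horocycle of height $4$ joins the vertical sides to the semicircle by two arcs of length less than $7$. The ends of these arcs give two points of $(A,A')$ of height $O(1)$, whose positions are within $O(1)$ of $\pi(P_l^-)$ and $\pi(P_l^+)$.

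If $P$ is $A$ or $A'$, this geodesic is vertical and again $\delta(c_l)=O(1)$. Otherwise, the position of each of the two points is within $O(1)$ of $\pi(A)$ or $\pi(A')$. By (2.3) the same holds for $H_*$, say with $A'$. Up to an error $O(1)$, the vector associated with $c_l$ in §2.2 is then $0$ or $\pm w$, where
$$w=\pi(A)-\pi(H_*).$$

If $\|w\|>2$, the ray $[H_*,A)$ enters the horoball of $P$. Then $P$ is a pencil on $X_e$, different from $P_e$. The vector $w$ is supported on the singular fibres of this conic bundle, and each component has norm at most $1$. By Lemma 5.1(2), at most seven of these fibres are singular for any given jump. By §2.2, only $O(1)$ singular fibres of $c_l$ are singular for a jump.

Lemma 4.1 now applies with $\delta$ and $\gamma$ both $O(1)$. It gives $n=O(1)$, a contradiction once $D$ is large. ∎

### 5.3. Thick families

From now on $D$ is fixed and $W$ is thick. Thus $u\cdot P\ge\theta:=1/(\sqrt2D)$ for all $u\in S_i$ and all pencils $P$.

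For $u\in S_i$, choose a geometric basis in which
$$u=m_0H-\sum m_aE_a,\qquad m_1\ge m_2\ge\dots\ge0,$$
with $m_0$ minimal. Call such a basis **reduced**. It satisfies $m_0\ge m_1+m_2+m_3$. Since $K\cdot u<0$, we also have $\sum_{a\ge1}m_a\le3m_0$.

**Lemma 5.3.** *There are constants $\ell>0$ and $0<\eta<1$, depending only on $D$, such that $m_9\ge\eta m_0$ whenever $u$ is at distance at least $\ell$ from the ends of $S_i$.*

*Proof.* Put $\mu=m_0-m_1\ge\theta$, so that $m_2\le\mu$ and $m_3\le\mu/2$. Then
$$1=u^2\ge m_0^2-m_1^2-m_2^2-m_3(3m_0-m_1-m_2)\ge m_0\mu-\tfrac52\mu^2 ,$$
and hence $m_0\le(\theta^{-2}+3)\mu$.

Let $\bar u$ be the projection of $u$ to the span of $H,E_1,\dots,E_8$. We claim that
$$\bar u^2\ge m_0\mu/9. \tag{5.2}$$
If $m_1\le m_0/3$, then $\bar u^2\ge m_0^2/9$. Otherwise, use $\mu^2\ge m_2^2+3m_3^2$ and $2m_3^2\le m_1\mu$ to get
$$\bar u^2\ge\mu^2+2m_1\mu-m_2^2-6m_3^2\ge m_1\mu/2\geq m_0\mu/6 .$$

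Suppose that $m_9<\eta m_0$. Then $\bar u^2\le1+3\eta m_0^2$. For small $\eta$, the inequalities above give $m_0\le C_1$, where $C_1$ depends only on $D$.

Let $u_\pm$ be the points of $S_i$ at distance $\ell$ from $u$. They are nef, and $u_++u_-=2\cosh(\ell)u$. So the multiplicities of $u_+$ are at most $2\cosh(\ell)m_a$. If $\eta$ is small in terms of $\ell$ and $C_1$, it follows that $\bar u_+^2\le2$.

The class $\bar u_+$ is nef on the blow-up of the eight points, and has product at least $\theta$ with every pencil of that surface. Inequality (5.2) applies to it in a reduced basis of that surface, and bounds its degree in this basis by $18/\theta$. The Weyl group of type $E_8$ is finite, so $u_+\cdot H\le C_2$, where $C_2$ depends only on $D$. Therefore $\cosh\ell=u\cdot u_+\le C_1C_2$. Choose $\ell$ so that this fails, and then choose $\eta$. ∎

**Lemma 5.4.** *There is $0<\varepsilon<\log2$, depending only on $D$, with the following property. If $u\in S_e$ and $u'\in S_{e'}$ are at distance at least $\ell$ from the ends, and $\operatorname{dist}(u,u')\le\varepsilon$, then $e=e'$.*

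*Proof.* Take $e^\varepsilon<1+\eta$ and $\sinh\varepsilon<\eta$. Use reduced bases for $u$ and $u'$, and assume $m_0'\le m_0$. Then $H'\cdot u<(1+\eta)m_0$.

Write $H'=\delta H-\sum\mu_pE_p$, where $\sum\mu_p=3\delta-3$ and $0\le\mu_p\le\delta-1$. If some base point of $H'$ is not blown up in $X_e$, the remaining $\mu_p$ sum to at most $3\delta-4$. In that case
$$H'\cdot u\ge\delta m_0-(\delta-1)(m_1+m_2+m_3)+m_3\ge(1+\eta)m_0,$$
a contradiction. So $X_e$ dominates the plane $H'$.

For $a\le9$ we have $u'\cdot E_a'\ge\eta$. Thus $u'$ is at distance greater than $\varepsilon$ from $E_a'^\perp$, and $u\cdot E_a'>0$. These nine points of the plane $H'$ are therefore blown up in $X_e$ as well.

Write $e=(f,i)$ and $e'=(f',i')$. By Lemma 5.1(1), $i=i'$, and $f^{-1}f'$ fixes a plane and nine independent points of it. Hence $f=f'$. ∎

**Proposition 5.5.** *If $W$ is thick, $d$ is large and the $g_i$ are generic, every normal subgroup $R$ of $F$ extends.*

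*Proof.* Take for $P_i$ the pencil of lines through a base point of $g_i^{-1}$, and suppose that $R$ does not extend. Split each side of the diagram at its point nearest to the plane $H_*$ of (2.3). A corner labelled $e=(f,i)$ is adjacent to two half-sides. Call *short* the one corresponding to $f$, and *long* the one corresponding to $fg_i$.

A point of either half-side is **high** if its height relative to $P_e$ exceeds $2D$. A point of the long half-side is **good** if its image is within $\varepsilon/3$ of a point of $S_e$ at distance at least $\ell$ from the ends. By thickness, no high point has its image within $\varepsilon/3$ of the image of a good point.

In the coordinates of $P_e$, both half-sides are vertical rays. The short one starts at bounded distance from $fH$, which has height $1/\sqrt2$. The long one starts at bounded distance from $fg_iH$. It then passes at bounded distance from $fH$, because the positions of the ends of $S_e$ differ by at most $2D$. Hence there is $\ell_1$, independent of $d$, such that:

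- on each side, the points that are neither good nor high have total length at most $\ell_1$;
- each long half-side contains an interval of good points of length $L-\ell_1$.

Let $x$ be the centre of an interval of good points of length $2\ell_1$. Follow the normal at $x$ until it reaches the cut locus of $\partial\Sigma$, at distance $\rho(x)$. The two minimizing segments from this point to the boundary form a simple arc, which joins two distinct lifts of sides. In a bigon, put $\rho(x)=0$ and use an arc across it.

There is $\rho_0>0$, depending only on $\varepsilon$ and $\ell_1$, such that if $\rho(x)<\rho_0$, the two lifts stay $\varepsilon/3$-close along the whole interval. The corresponding points of the second lift are not high, so one of them is good. By Lemma 5.4, the two long half-sides have the same label.

By Lemma 3.1(1), the arc then cuts off a disc without punctures. Since the labels agree and a corner has only one long half-side, the boundary path of this disc stays in one side. So the two lifts coincide, a contradiction.

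Thus $\rho(x)\ge\rho_0$ at all such points, and
$$\operatorname{Area}(\Sigma)\ge\rho_0(L-3\ell_1)\,C .$$
But $V\le C+1$ and $N\le C$, so (3.1) gives $\operatorname{Area}(\Sigma)\le3\pi C$. This is impossible when $L=\operatorname{arccosh}d$ is large. ∎

Propositions 5.2 and 5.5 complete the proof of the Main Theorem.

*Proof of Theorem A(3).* A product of $m$ generic quadratic maps is generic in its homaloidal type. Its intermediate planes $H_0,\dots,H_m$ satisfy $H_a\cdot H_b=2^{|a-b|}$. So $[H_a,H_0]$ and $[H_a,H_m]$ are orthogonal, and $H_a$ is within $\operatorname{arccosh}\sqrt2$ of $[H_0,H_m]$. Every point of this segment is then at bounded distance from a plane, and the family is thick if $D$ was chosen large enough. Proposition 5.5, with $r=1$ and $R=F$, gives $\langle\!\langle g\rangle\!\rangle\cap J=\{1\}$. ∎

## 6. Relations of length one and two

We now prove Theorem A(2). Let $d\geq 2$, and let $J_d$ be the set of elements of $J$ of degree $d$.

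**Lemma 6.1** (Gizatullin [Gi]). *A normal subgroup of $G$ that meets $J$ non-trivially is equal to $G$.*

*Proof.* The simple group $\mathsf{PSL}_2(\mathbf k(x))$ is normal in $J$ and has trivial centralizer there. So our subgroup contains it. It thus contains a non-trivial linear map, and hence all of $\mathsf{PGL}_3(\mathbf k)$. The standard quadratic involution is conjugate to a linear map, and the Noether–Castelnuovo theorem concludes. ∎

### 6.1. Length one

An element $g\in\mathsf V_d$ sends the pencil of lines through a point $p$ to the pencil of lines through a point $p'$. It conjugates their stabilizers $J_p$ and $J_{p'}$. If $p=p'$, apply Lemma 6.1.

Otherwise, $J_p$ and $J_{p'}$ have the same image in $G/\langle\!\langle g\rangle\!\rangle$. Together they generate $G$, because the stabilizers of two points generate $\mathsf{PGL}_3(\mathbf k)$. If the quotient is non-trivial, Lemma 6.1 shows that it is isomorphic to $J_p$. The action of $J_p$ on the base of its pencil then gives a non-trivial homomorphism $G\to\mathsf{PGL}_2(\mathbf k)$ whose kernel meets $J_p$ non-trivially. This contradicts Lemma 6.1. ∎

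### 6.2. Length two

**Proposition 6.2.** *Elements of finite order are Zariski dense in $J_d$.*

*Proof.* Up to linear conjugacy, a generic element of $J_d$ is
$$j(x,y)=(\zeta x,\,M(x)\cdot y),\qquad M(x)=A_0+A_1x+\dots+A_dx^d,$$
where $A_{d-1}$ is upper triangular and $A_d$ is strictly upper triangular.

Let $N$ be an odd prime different from the characteristic, and $\zeta$ a primitive $N$-th root of unity. Then $j^N$ is given by the matrix $\Pi(x)=M(\zeta^{N-1}x)\cdots M(x)$. Its trace is invariant under $x\mapsto\zeta x$, and $A_d$ is nilpotent, so
$$\operatorname{tr}\Pi(x)=\sum_{a=0}^{d-1}c_a\,x^{aN}.$$
If all the $c_a$ vanish, then $j^{2N}=1$.

Substitute $t^{a^2}A_a$ for $A_a$. Among the sequences of $N$ integers with sum $aN$, only the constant one minimizes the sum of squares. Hence
$$c_a=t^{Na^2}\big(\operatorname{tr}A_a^N+O(t)\big).$$
Suppose that each $A_a$ with $a<d$ has eigenvalues $\lambda_a\neq0$ and $-\omega_a\lambda_a$, where $\omega_a$ is a primitive $N$-th root of unity. Then $\operatorname{tr}A_a^N=0$, and the derivative of this equation in the direction of the identity matrix is non-zero. By Hensel's lemma, the point lifts to a solution of $c_0=\dots=c_{d-1}=0$ over $\mathbf k[[t]]$.

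Let $\Psi(\zeta,A_0,\dots,A_d)$ be a non-zero polynomial vanishing at all maps $j$ of finite order. Multiplying it by another polynomial, we may assume that it also vanishes at the parameters that do not define a map of degree $d$. Then it vanishes on the lifted solutions.

The coefficient of the lowest power of $t$ in $\Psi(\zeta,t^{a^2}A_a)$ is therefore a non-zero polynomial vanishing at all the points described above. These points are Zariski dense as $N$ varies, since $\zeta,\omega_0,\dots,\omega_{d-1}$ range independently over sets with $N-1$ elements. This is a contradiction. ∎

Put $\iota(x,y)=(y,x)$ and $h(x,y)=(\alpha x+\beta,y)$. Both $h$ and $h'=\iota h\iota$ lie in $J$. Let $j\in J_d$ have finite order $m$, and let $g=\iota jh\in\mathsf V_d$. Modulo $\langle\!\langle g^2\rangle\!\rangle$ we have
$$\iota j\iota\equiv(h'jh)^{-1},$$
and therefore $(h'jh)^m\in\langle\!\langle g^2\rangle\!\rangle$.

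The map $h'jh$ acts on the base by $x\mapsto b(\alpha x+\beta)$, where $b$ is the base map of $j$. The invariant $\operatorname{tr}^2/\det$ of this homography is a non-constant function of $(\alpha,\beta)$. So $(h'jh)^m\ne1$ for generic $h$, and Lemma 6.1 gives $\langle\!\langle g^2\rangle\!\rangle=G$.

By Proposition 6.2, the closure of the set of such $g$ contains $\iota J_d$. This set is invariant under linear conjugacy, and the linear conjugates of $\iota J_d$ are dense in $\mathsf V_d$. Theorem A is proved. ∎

## 7. Complements

### 7.1. Proof of Theorem B

Put $\kappa=|\mathbf k|$. A group of cardinality at most $\kappa$ embeds in an infinite simple group $\Gamma$ of cardinality $\kappa$, which can be taken finitely generated if $\kappa$ is countable (see [Hall]). The elements of order greater than $2$ generate $\Gamma$, since they generate a non-trivial normal subgroup. We can thus choose generators $(\gamma_i)_{i\in I}$ such that the $\gamma_i^{\pm1}$ are pairwise distinct, with $I$ finite if $\kappa$ is countable.

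Choose $g_i\in\mathsf V_{25}$ so that the Main Theorem applies to every finite subfamily. If $\kappa$ is uncountable, take independent generic points over a countable subfield on which all the $U_r$ are defined. Let $F$ be the free group that they generate, and $R$ the kernel of the map $g_i\mapsto\gamma_i$. It contains no word of length $1$ or $2$. Any identity involves finitely many generators, so $\langle\!\langle R\rangle\!\rangle\cap F=R$.

By §6.1, each $g_i$ normally generates $G$. Zorn's lemma then gives a maximal proper normal subgroup $N\supset R$, and $N$ contains no $g_i$. As $\Gamma$ is simple, $N\cap F=R$. So $\Gamma$ embeds in the simple group $G/N$.

It remains to count these subgroups. If $\kappa$ is countable, there are $2^{\aleph_0}$ finitely generated groups, and each quotient of $G$ contains only countably many of them.

If $\kappa$ is uncountable, choose $\Gamma$ and its generators so that $\kappa$ generators have order $3$ and $\kappa$ have order $5$. Keep the $g_i$ fixed and reindex the $\gamma_i$. The set $\{i: g_i^3\in N\}$ can then be any subset of $I$ that has cardinality $\kappa$ and whose complement has cardinality $\kappa$. This gives $2^\kappa$ different subgroups $N$. ∎

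### 7.2. Other fields

Let $\mathbf k_0$ be an infinite field with algebraic closure $\mathbf k$. The $\mathbf k_0$-points are dense in $\mathsf V_d$, and a normal closure in $\mathrm{Bir}(\mathbb P^2_{\mathbf k_0})$ is contained in the normal closure in $G$. So the Main Theorem for $\mathsf V_d$, $d\geq 25$, also holds in $\mathrm{Bir}(\mathbb P^2_{\mathbf k_0})$.

## References

[Ag] I. Agol, *Bounds on exceptional Dehn filling*, Geom. Topol. 4 (2000).

[BC] J. Blanc, A. Calabri, *On degenerations of plane Cremona transformations*, Math. Z. 282 (2016).

[BCM] C. Bisi, A. Calabri, M. Mella, *On plane Cremona transformations of fixed degree*, J. Geom. Anal. 25 (2015).

[BLZ] J. Blanc, S. Lamy, S. Zimmermann, *Quotients of higher-dimensional Cremona groups*, Acta Math. 226 (2021).

[Bö] K. Böröczky, *Packing of spheres in spaces of constant curvature*, Acta Math. Acad. Sci. Hungar. 32 (1978).

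[BSY] J. Blanc, J. Schneider, E. Yasinsky, *Birational maps of Severi–Brauer surfaces, with applications to Cremona groups of higher rank*, arXiv:2211.17123.

[CGL] S. Cantat, V. Guirardel, A. Lonjou, *Elements generating a proper normal subgroup of the Cremona group*, Int. Math. Res. Not. (2021).

[CL] S. Cantat, S. Lamy, *Normal subgroups in the Cremona group*, with an appendix by Y. de Cornulier, Acta Math. 210 (2013); long version, arXiv:1007.0895.

[De] T. Delzant, *Sous-groupes distingués et quotients des groupes hyperboliques*, Duke Math. J. 83 (1996).

[DGO] F. Dahmani, V. Guirardel, D. Osin, *Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces*, Mem. Amer. Math. Soc. 245 (2017).

[Gi] M. Gizatullin, *The decomposition, inertia and ramification groups in birational geometry*, Aspects Math. E25, Vieweg, 1994.

[Hall] P. Hall, *On the embedding of a group in a join of given groups*, J. Austral. Math. Soc. 17 (1974).

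[Har] B. Harbourne, *Blowings-up of $\mathbb P^2$ and their blowings-down*, Duke Math. J. 52 (1985).

[La] M. Lackenby, *Word hyperbolic Dehn surgery*, Invent. Math. 140 (2000).

[Lo] A. Lonjou, *Non simplicité du groupe de Cremona sur tout corps*, Ann. Inst. Fourier 66 (2016).

[LPU] A. Lonjou, P. Przytycki, C. Urech, *Finitely generated subgroups of algebraic elements of plane Cremona groups are bounded*, arXiv:2307.01334.

[LS] H.-Y. Lin, E. Shinder, *Motivic invariants of birational maps*, Ann. of Math. 199 (2024).

[Na] M. Nagata, *On rational surfaces II*, Mem. Coll. Sci. Univ. Kyoto 33 (1960).

[Ol] A. Yu. Olshanskii, *SQ-universality of hyperbolic groups*, Mat. Sb. 186 (1995).

[Pu] J. Purcell, *Hyperbolic knot theory*, arXiv:2002.12652.

[SB] N. I. Shepherd-Barron, *Some effectivity questions for plane Cremona transformations in the context of symmetric-key cryptography*, arXiv:1311.6608.
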